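\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathbb G}
\newcommand{\T}{\mathbb T}
\newcommand{\nc}{\nleftrightarrow}
\DeclareMathOperator{\alt}{alt}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Down}{Down}
\DeclareMathOperator{\Ent}{Ent}

\begin{document}
\title{The roughness exponent of the percolation interfaces\\ is zero in dimensions three and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider Bernoulli bond percolation in dimension $d\geq3$, with any parameter $p>p_c$. A hyperplane splits the boundary of a box of side $n$ in two parts, and we condition these parts to be disconnected. We prove that the resulting interface stays within distance $n^{o(1)}$ of the hyperplane, whatever its orientation. The same bound holds for integer-valued height functions with a convex interaction, at every slope and every temperature. The proof uses neither expansions nor reflection positivity. It rests on a geometric property of the optimal transport between pieces of a log-supermodular measure.
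\end{abstract}

\section{Introduction}
Seen from far away, the frontier between two coexisting phases is a surface selected by the surface tension. The Wulff theorems make this precise, in the plane \cite{DKS} and in higher dimensions \cite{Cerf,Bod,CP}. For $d\geq 3$, they locate the phases in a box of side $n$ only at the macroscopic scale. The actual fluctuations should be much smaller. They are of order $\sqrt n$ in the plane \cite{GI}. For $d\geq3$ they are expected to be at most logarithmic, for every orientation and in the whole coexistence regime.

This prediction has been confirmed in special situations. Dobrushin \cite{Dob} proved that the horizontal Ising interface is rigid at low temperature, and van Beijeren \cite{vB} reached the critical temperature of dimension $d-1$. Recently, Jiang and Lang \cite{JL} used the infrared bound to rule out a roughening transition for this interface when $d\geq4$. Laslier and Lubetzky \cite{LL} obtained a Gaussian limit for tilted Ising interfaces in $d=3$ at low temperature. For percolation, Gielis and Grimmett \cite{GG} proved that the horizontal interface is rigid when $p$ is close to $1$. Each of these works needs either a small parameter, or a reflection inequality for Ising spins together with a horizontal interface.

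Cerf and Zhou \cite{CZ} defined the percolation interface through a coupling, and showed that for $p$ close to $1$ it stays near the pivotal edges. They asked what happens for all $p>p_c$, and they singled out the geometry of the set of the pivotal edges as the key to the fluctuations. Our aim is to locate this set, for every supercritical parameter and every orientation.

Let $\Lambda$ be a finite subset of $\Z^d$ and let $\partial\Lambda$ be the set of its sites having a neighbour outside. We split $\partial\Lambda$ into a top part $T$ and a bottom part $B$. We consider bond percolation $P_p$ on the edges of $\Lambda$, conditioned on the event $\{T\nc B\}$ that no open path joins $T$ to $B$. We write $O(B)$ for the set of the sites connected to $B$, and $\conv B$ for the convex hull of $B$.

\begin{thm}\label{main}
Let $d\geq3$, $p_c<p<1$ and $\varepsilon>0$. There exist $c>0$ and $n_0$ such that, for any $n\geq n_0$, any $\Lambda\subset[-n,n]^d\cap\Z^d$ and any partition $(T,B)$ of $\partial\Lambda$,
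$$P_p\Big(\exists y\in O(B),\ \dist(y,\conv B)\geq n^\varepsilon\ \Big|\ T\nc B\Big)\leq\exp(-c\ln^2n).$$
\end{thm}

Let $Y$ be the conditioned configuration and let $X\geq Y$ be an unconditioned one, coupled with $Y$ in any way. As in \cite{CZ}, the interface $\mathcal I$ is the set of the edges where $X$ and $Y$ differ. The set $\mathcal P$ of the pivotal edges consists of the edges joining $O(T)$ to $O(B)$ in $Y$.

\begin{cor}\label{dob}
Let $\Lambda=[-n,n]^d\cap\Z^d$, let $H$ be a hyperplane, and let $T,B$ be the parts of $\partial\Lambda$ lying on the two sides of $H$. For $d,p,\varepsilon$ as above and $n$ large, uniformly in $H$,
$$P\big(\exists e\in\mathcal P\cup\mathcal I,\ \dist(e,H)\geq n^\varepsilon\big)\leq\exp(-c\ln^2n).$$
\end{cor}

Thus the whole interface, with its overhangs and its spikes, lies in a slab of thickness $n^{o(1)}$. In other words, its roughness exponent is zero. For $p$ away from $1$, we know of no earlier published bound of the form $n^{1-c}$, even when $H$ is horizontal.

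The method applies also to height functions. Let $D\geq2$, let $u\in\R^D$, and let $\mathcal V:\Z\to\R$ be convex and tend to $+\infty$ at $\pm\infty$. We give to each $\phi:\Z^D\to\Z$ which equals $\lfloor u\cdot x\rfloor$ outside $[-n,n]^D$ a probability proportional to $\exp(-\sum\mathcal V(\phi_{x+e_i}-\phi_x))$, the sum being over the edges meeting the box.

\begin{thm}\label{height}
For any such $D,u,\mathcal V$ and any $\varepsilon>0$, there is $c>0$ such that, for $n$ large,
$$P\Big(\max_x|\phi_x-u\cdot x|\geq n^\varepsilon\Big)\leq\exp(-n^c).$$
\end{thm}

\noindent Sheffield \cite{She} conjectured that all slopes are localised when $D\geq3$. Adhikari, Gheissari and Peled \cite{AGP} proved this when two coordinates have zero slope and an even, low-temperature interaction. Theorem~\ref{height} gives the conjectured exponent without these restrictions, but it does not give localisation.

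Here is the plan of the proof. We first put the interface on a tilted torus, where it is translation invariant. We show that overhangs are rare, so that most columns carry a well-defined height. By an inequality of van den Berg, H\"aggstr\"om and Kahn \cite{BHK}, any scaling limit of these heights has, after smoothing, a density $e^{-U}$ with $U$ submodular and invariant under the addition of constants. Such a function is convex. This mechanism is classical in discrete convex analysis \cite{Mur} and for random surfaces \cite{She}.

The central step is theorem~\ref{pack}. We condition such a field on several events and we couple the conditioned fields by optimal transport. Their differences form a map $\zeta$ from the index set to a Euclidean space. If the field is H\"older continuous, then the image of $\zeta$ contains only $o(s^{-2})$ points at mutual distance $s$. For a Gaussian field, this is a statement about functions of finite energy on an electrical network, close in spirit to the bounds on the martingale dimension of fractals \cite{Hino}. On the other hand, if the heights had polynomial fluctuations in all directions, then a planar argument would produce $cs^{-2}$ such points. Hence there are two distant columns whose heights stay close. One such pair is enough to build a barrier for the interface in $\Lambda$.

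Our results leave several questions open.
\smallskip

\noindent{\bf Question 1.} Can $n^\varepsilon$ be replaced by $C\ln n$? Our proof uses a compactness argument and gives no explicit rate.
\smallskip

\noindent{\bf Question 2.} In \cite{CZ}, the lateral faces of the box are free, a case which we do not cover. Does the interface then lie in a random horizontal slab of thickness $n^{o(1)}$?
\smallskip

\noindent{\bf Question 3.} Does theorem~\ref{main} hold for the FK and the Ising models? Sections~\ref{s.pack} and~\ref{s.rigid} do not depend on the model, but the other sections use the independence of the edges.
\smallskip

Section~\ref{s.model} contains the notations and the correlation inequality. In section~\ref{s.dens} we prove a density estimate for the two clusters, and in section~\ref{s.over} we control the overhangs. The heights are studied in section~\ref{s.height}. Section~\ref{s.pack} contains the transport argument, and section~\ref{s.rigid} produces the two distant columns. The theorems are proved in section~\ref{s.end}.

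\section{The model and notations}\label{s.model}
\subsection{Geometric definitions}
\paragraph{The scales.} We fix $d\geq 3$, $p\in\,]p_c,1[$ and an integer $\beta\geq20$, and we put $D=d-1$. For a large integer $W$, we set
$$t=W^{d^2+d+1},\qquad L=t^\beta,\qquad \ell=\lceil\ln^2L\rceil .$$
The positive constants $c,C$ depend only on $d,p,\beta$ and may change from line to line. All the statements hold for $W$ large, and all the limits are taken as $W\to\infty$. On lattices we use the supremum distance, and $\Lambda(y,r)$ is the ball of centre $y$ and radius $r$.

\paragraph{The cylinder.} Let $u\in[-1,1]^D\cap(W/L)\Z^D$. Our estimates are uniform in $u$. We work on the graph
$$\G=\Z^d\big/\big\{(Lx,Lu\cdot x):x\in\Z^D\big\}.$$
It is a union of vertical columns, indexed by $\T=(\Z/L\Z)^D$. The altitude of a site $(x,z)$ is $\alt(x,z)=z-u\cdot x$. It is well defined on $\G$.

\paragraph{The boundary conditions.} A pair $(T,B)$ of disjoint subsets of $\G$ is \emph{ordered} if $T+e_d\subset T$ and $B-e_d\subset B$. It is \emph{standard} if moreover, for some $a\in\R$, we have $B=\{\alt\leq a\}$ and $T\supset\{\alt>a+L\}$.

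\subsection{The disconnection probabilities}
We write $Z(T,B)=P_p(T\nc B)$ and $P_{T,B}=P_p(\,\cdot\mid T\nc B)$.

\begin{lem}\label{bhk}
On any graph whose edges are open independently, for any sets of sites,
$$Z(T_1,B_1)\,Z(T_2,B_2)\leq Z(T_1\cup T_2,B_1\cap B_2)\,Z(T_1\cap T_2,B_1\cup B_2).$$
\end{lem}
\begin{proof}
Let $T=T_1\cap T_2$ and $B=B_1\cap B_2$. We may assume that $Z(T,B)>0$. We use theorem~1.5 of \cite{BHK}, which holds for sets of sites as well as for single sites. Under $P_{T,B}$, two decreasing events of $O(T)$ are positively correlated, and so are two decreasing events of $O(B)$. A decreasing event of $O(T)$ and a decreasing event of $O(B)$ are negatively correlated. Let $\mathcal A_i=\{O(T)\cap B_i=\emptyset\}$ and $\mathcal B_i=\{O(B)\cap T_i=\emptyset\}$. Since $\{T_i\nc B_i\}\subset\mathcal A_i\cap\mathcal B_i$,
$$\prod_{i=1,2}\frac{Z(T_i,B_i)}{Z(T,B)}\leq\prod_{i=1,2}P_{T,B}(\mathcal A_i)P_{T,B}(\mathcal B_i)\leq P_{T,B}(\mathcal A_1\cap\mathcal A_2)\,P_{T,B}(\mathcal B_1\cap\mathcal B_2).$$
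This is the claimed inequality.
\end{proof}

For a set of sites $I$, let $\varphi(I)=P_{T,B}(O(B)\cap I=\emptyset)=Z(T\cup I,B)/Z(T,B)$. The lemma gives the first two properties below, and the third follows from the second by translation.
\begin{itemize}
\item[(M1)] $\varphi(I\cup I')\geq\varphi(I)\varphi(I')$.
\item[(M2)] $\varphi(I)$ does not decrease when $T$ is enlarged or $B$ is reduced.
\item[(M3)] If $T+y\subset T$ and $B-y\subset B$, then $\varphi(I+y)\geq\varphi(I)$.
\end{itemize}
The same properties hold with $T$ and $B$ exchanged.

A function $U$ is submodular if $U(y\vee y')+U(y\wedge y')\leq U(y)+U(y')$. A function $f\geq0$ is log-supermodular if $f(y\vee y')f(y\wedge y')\geq f(y)f(y')$. The latter property is preserved by products, by pointwise limits, and by integration over some of the variables \cite{AD,KR}.

\subsection{The good sites and the slabs}
\paragraph{The good sites.} An open cluster is \emph{large} if its diameter is at least $\ell$, and \emph{small} otherwise. A site $y$ is \emph{good} if two conditions hold: every vertical segment of $\ell$ sites in $\Lambda(y,6\ell)$ meets a large cluster, and the sites of $\Lambda(y,6\ell)$ lying in large clusters are all connected inside $\Lambda(y,8\ell)$. Otherwise $y$ is \emph{bad}. This depends only on the edges of $\Lambda(y,8\ell)$.

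A site is bad with $P_p$-probability at most $e^{-c\ell}$. For the first condition, this follows from percolation in disjoint horizontal slabs \cite{GM}. For the second, it is the usual local uniqueness estimate \cite{Pis,PP}. Among $C\ell^dk$ bad sites, we can find $k$ whose boxes are disjoint. Hence, for any set $A$ of at most $L^{d+1}$ sites and any integer $k\geq1$,
\begin{equation}\label{bad}
P_p\big(A\text{ contains at least }C\ell^dk\text{ bad sites}\big)\leq e^{-c\ell k}.
\end{equation}

\paragraph{The filled clusters.} For $y$ good, let $K(y)$ be the unique large cluster meeting $\Lambda(y,6\ell)$. Let $(T,B)$ be ordered and suppose that $T\nc B$. Let $E_B$ be the union of $O(B)$ and of the small clusters which avoid $T$ and come within distance $\ell$ of $O(B)$. This set avoids $O(T)$, and the edges leaving it are closed. We define $E_T$ symmetrically. The following facts hold, and also with $T,B$ exchanged.
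\begin{itemize}
\item[(G1)] If $y,y'$ are neighbouring good sites, then $K(y)=K(y')$.
\item[(G2)] If $y$ is good and $O(B)$ meets $\Lambda(y,3\ell)$, then $K(y)\subset O(B)$.
\item[(G3)] Both endpoints of an edge leaving $E_B$ are bad.
\end{itemize}
The first fact is clear. In (G2), the cluster meeting $\Lambda(y,3\ell)$ and $B$ is either $K(y)$ or small. If it is small, then $B$ meets $\Lambda(y,4\ell)$, so $B$ contains a vertical segment which meets $K(y)$. For (G3), let $y$ be a good site within distance $1$ of $E_B$. By (G2), we have $K(y)\subset O(B)$, and $O(T)$ avoids $\Lambda(y,3\ell)$. Every site of $\Lambda(y,1)$ is within distance $\ell$ of $K(y)$, and its cluster is $K(y)$ or is small. Thus $\Lambda(y,1)\subset E_B$.

\paragraph{The slabs.} For an integer $M\leq L$ and $a\in\R$, let $B_a=\{\alt\leq a\}$ and $T_a=\{\alt>a+M\}$. The altitudes form a discrete group containing $\Z$, so the pairs $(T_a,B_a)$ are translates of each other. Thus $Z_M=Z(T_a,B_a)$ does not depend on $a$. By (G3), the disconnection forces a bad site in each column, and \eqref{bad} yields
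\begin{equation}\label{ZM}
Z_M\leq\exp(-\ell^{-C}L^D).
\end{equation}
A slab of height $L$ contains two disjoint slabs of height $\lceil L/3\rceil$, whence $Z_L\geq\frac32Z_{\lceil L/3\rceil}$. We can therefore fix $M\in\,]L/3,L]$ such that
\begin{equation}\label{choiceM}
Z_{M-1}\leq\Big(1-\frac1{3L}\Big)Z_M .
\end{equation}
We write $Q_a=P_{T_a,B_a}$. Under the measure $Q$, the level $a$ is uniform in $[0,1]$ and the configuration has law $Q_a$.

\section{The density of the two clusters}\label{s.dens}
The following proposition is an analogue of the density estimates for minimal surfaces, and its proof follows the same scheme.

\begin{prop}\label{dens}
Let $(T,B)$ be standard. With $P_{T,B}$-probability at least $1-e^{-c\ell}$, the following holds for all $y$ with $|\alt(y)-a|\leq3L$ and all $1\leq r\leq L/10$.
\begin{itemize}
\item[(a)] The ball $\Lambda(y,r)$ contains at most $\ell^Cr^{d-1}$ bad sites.
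\item[(b)] If $y$ is bad, then both $O(T)$ and $O(B)$ meet $\Lambda(y,8\ell)$.
\item[(c)] If $y\in O(T)$ and $\Lambda(y,r)\cap T=\emptyset$, then $\Lambda(y,r)$ contains at least $\ell^{-C}r^d$ sites of $O(T)$. It also contains a vertical segment of at least $\ell^{-C}r$ sites which avoids $O(B)$. The same holds with $T,B$ exchanged.
\end{itemize}
\end{prop}
\begin{proof}
Since $\ell\gg\ln L$, union bounds over the sites and the integer radii are harmless.

For (a), we condition on the edges having no endpoint in $\Lambda(y,r+8\ell)$. If they do not connect $T$ to $B$, we can ensure the disconnection by closing the edges which leave this ball and those which leave $B$ inside it. This has probability at least $\exp(-C(r+\ell)^{d-1})$. We conclude with \eqref{bad}, applied with $k=\lceil r+\ell\rceil^{d-1}$.

For (b), we condition on $O(T)$. The edges which do not touch $O(T)$ are then independent with parameter $p$. So the probability that $y$ is bad and $O(T)$ avoids $\Lambda(y,8\ell)$ is at most $e^{-c\ell}$. The same holds for $O(B)$.

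For (c), let $j\leq r$, and let $A_j$ be the set of the sites at distance $j+1$ from $y$ which are connected to $T$ outside $\Lambda(y,j)$. Given the edges having no endpoint in $\Lambda(y,j)$, we can ensure the disconnection by closing the at most $|A_j|$ edges from $A_j$ to $\Lambda(y,j)$. By \eqref{bad}, we may therefore assume that, for all such $j$, the ball $\Lambda(y,j-8\ell)$ contains at most $C\ell^d(|A_j|+1)$ bad sites.

Suppose that $y\in O(T)$ and set $N_i=|O(T)\cap\Lambda(y,i)|$. This sequence is strictly increasing for $i\leq r$, and $|A_j|\leq N_{j+1}-N_j$. For $i+12\ell\leq r$, consider an edge leaving $E_T\cap\Lambda(y,i+3\ell)$. By (G3), its inner endpoint is either bad, or at distance $i+3\ell$ from $y$ and within distance $2\ell$ of $O(T)$. The isoperimetric inequality in $\Z^d$ gives
$$N_i^{1-1/d}\leq C\ell^d\,(N_{i+12\ell}-N_i).$$
Thus $N_{i+12\ell}^{1/d}\geq N_i^{1/d}+c\ell^{-d}$. Since $N_0=1$, the volume bound follows.

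Finally, let $k=\lfloor\ell^{-C'}r\rfloor$. By (a), at most $k\ell^Cr^{d-1}$ sites of $\Lambda(y,r/2)$ have a bad site among the $k$ sites above them. For $C'$ large, some site of $O(T)\cap\Lambda(y,r/2)$ has none. By (G3), this site and the $k$ sites above it lie in $E_T$, which avoids $O(B)$.
\end{proof}

\section{The overhangs}\label{s.over}
We work under $Q$. For $x\in\T$, consider the bad sites with $|\alt-a|\leq2L$ which lie in the columns within distance $1$ of $x$. Let $\mathcal N_x\geq1$ be the minimal number of intervals of length $t$ needed to cover their altitudes. We say that the column $x$ is \emph{thin} if $\mathcal N_x=1$.

\begin{prop}\label{thin}
For any $x\in\T$, we have $E_Q(\mathcal N_x-1)\leq\ell^C/W$.
\end{prop}

\noindent We shall show that the part of the interface which faces downwards has an extra cost. To this end we use a periodic cell problem, as in the theory of plane-like minimisers \cite{CL,CT}.

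\subsection{The cell problem}
Let $\Box=\{0,\dots,W\}^d$. We cover $\G$ by the cubes $w+\Box$, where $w$ ranges over the image of $W\Z^d$. Let $\Sigma$ be the union of their boundaries. The points $w$ are arranged in $S=(L/W)^D$ vertical \emph{stacks}. We replace an edge shared by $k$ cubes by $k$ parallel edges, one for each cube, each closed with probability $(1-p)^{1/k}$. The cubes become independent and the law of the connections is unchanged.

For $A\subset\partial\Box$ and $\psi:\partial\Box\to\R$, we set
$$F(A)=-\ln P(A\nc\partial\Box\setminus A\text{ in }\Box),\qquad F(\psi)=\int_\R F(\{\psi>s\})\,ds .$$
By lemma~\ref{bhk}, the set function $F$ is submodular, so its extension is convex \cite{Lov}. It is thus a seminorm. Since $c\leq F(A)\leq CW^D$ for $A\neq\emptyset,\partial\Box$, we have
\begin{equation}\label{Fosc}
c\osc\psi\leq F(\psi)\leq CW^D\osc\psi,
\end{equation}
where $\osc\psi=\max\psi-\min\psi$. For $g\in\R^d$, we define
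$$\tau(g)=\min\big\{F(\psi):\ \psi(y+We_j)-\psi(y)=g_j\text{ whenever }y,y+We_j\in\partial\Box\big\}.$$
This is a seminorm, invariant under the permutations and the sign changes of the coordinates.

A \emph{colouring} is a map $f:\Sigma\to\{0,1\}$ equal to $0$ on $B_a$ and to $1$ on $T_a$. It is \emph{respected} if no open path joins two sites of different colours. Under $P_p$, this has probability $e^{-\mathcal H(f)}$, where $\mathcal H(f)=\sum_wF(f(w+\cdot))$.

Let $q=(-u,1)$ and let $\psi$ be a minimiser for $\tau(q)$. We extend it to $\Sigma$ by $\psi(w+y)=\psi(y)+q\cdot w/W$. By \eqref{Fosc}, the oscillation of $W\psi-\alt$ is at most $CW^d$. The integral of $s\mapsto\mathcal H(1_{\psi>s})$ over any interval of length $1$ equals $S\tau(q)$. So there is a colouring $f$ with $\mathcal H(f)\leq S\tau(q)$ which changes colour only in the middle third of the slab. If it is respected, then $T_a\nc B_a$. Therefore
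\begin{equation}\label{lower}
Z_M\geq e^{-S\tau(q)},
\end{equation}
and \eqref{ZM} gives $\tau(q)\geq\ell^{-C}W^D$.

Choose $\xi\in\R^d$ such that $\xi\cdot g\leq\tau(g)$ for all $g$, with equality at $q$. Since $q_d=\max|q_j|$, the symmetries of $\tau$ allow us to require that $\xi_d=\max|\xi_j|$. Thus $\xi_d\geq\ell^{-C}W^D$. As $\tau$ is even in $g_d$, we have
\begin{equation}\label{calib}
\tau(g)\geq\xi\cdot g+2\xi_d\max(-g_d,0).
\end{equation}

\subsection{The cost of the downward area}
Let $R=W^d$. For a colouring $f$, we set
$$\varrho(y)=R^{-d}\sum_{i\in\{0,\dots,R-1\}^d}f(y+Wi),\qquad g_j(w)=\varrho(w+We_j)-\varrho(w),$$
and $\Down(f)=\sum_w\max(-g_d(w),0)$.

\begin{lem}\label{cost}
If at most $k$ edges of $\Sigma$ have endpoints of different colours, then
$$\mathcal H(f)\geq S\tau(q)+2\xi_d\Down(f)-Ck .$$
\end{lem}
\begin{proof}
By convexity, $\mathcal H(f)\geq\sum_wF(\varrho(w+\cdot))$. Call a cube mixed if $f$ is not constant on its boundary. There are at most $Ck$ mixed cubes. Let $y,y+We_j\in\partial\Box$. The sum defining $\varrho(w+y+We_j)-\varrho(w+y)$ telescopes in the direction $j$. It differs from $g_j(w)$ by at most $R^{-d}$ times the number of mixed cubes $w+Wi+\Box$ with $i\in\{0,\dots,R\}^d$ and $i_j\in\{0,R\}$.

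Let $e(w)$ be the sum of these bounds over $j$, so that $\sum_we(w)\leq Ck/R$. We keep the values of $\varrho(w+\cdot)$ on $\partial\Box\cap[0,W[^d$ and we change the others by at most $e(w)$, to obtain a competitor for $\tau(g(w))$. By \eqref{Fosc},
$$\mathcal H(f)\geq\sum_w\tau(g(w))-CW^Dk/R .$$
The sum $\sum_wg(w)$ does not change when $\varrho$ is modified at finitely many points. Computing it with $\min(1,\max(0,\alt/W))$ in place of $\varrho$, we find $Sq$. We conclude with \eqref{calib}.
\end{proof}

\subsection{Proof of proposition~\ref{thin}}
We fix $a$ and we work on the event of proposition~\ref{dens}. By (a) and (G3), at most $\ell^CL^D$ edges leave $E_B$. A site belongs to at most $d$ of the translates $\Sigma+(i,\dots,i)$, $0\leq i<W$. So one of these translates contains at most $k=\lceil\ell^CL^D/W\rceil$ of these edges. On this translate, the indicator function $f$ of $\G\setminus E_B$ is a respected colouring.

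There are at most $L^{Ck}$ choices for a translate and a colouring with at most $k$ bicoloured edges. By lemma~\ref{cost} and \eqref{lower}, the $Q_a$-probability that one of them is respected and satisfies $\xi_d\Down\geq\ell k$ is at most $e^{-\ell k}$. We may therefore assume that
\begin{equation}\label{down}
\Down(f)\leq\ell^CS/W .
\end{equation}

To lighten the notation, suppose that the translate is $\Sigma$. Let $r=RW$. To a site $y$ we associate the point $w(y)$ such that $y\in w(y)+W\lfloor R/2\rfloor(1,\dots,1)+[0,W[^d$. This associates a stack to each column, and $W^D$ columns to each stack.

Let $y$ be within distance $1$ of a bad site with $|\alt-a|\leq2L$. By (b) and (c), each of $O(T_a)$ and $O(B_a)$ has at least $\ell^{-C}r^d$ sites in $\Lambda(y,r/3)$. Indeed, we apply (c) with the radius $r/8$, unless the ball meets $T_a$ or $B_a$, in which case the corresponding bound is obvious. By (a), the cubes containing an edge which leaves $E_B$ fill at most a fraction $\ell^C/W$ of $w(y)+[0,r]^d$. It follows that
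\begin{equation}\label{mid}
\ell^{-C}\leq\varrho(w(y))\leq1-\ell^{-C}.
\end{equation}

In the stack of a column $x$, let $N$ be the number of the points $w$ with $0<\varrho(w)<1$, and let $\delta$ be the total decrease of $\varrho$ when we go upwards. These $N$ points form runs, separated by points where $\varrho\in\{0,1\}$. Between two runs containing a value as in \eqref{mid}, the function $\varrho$ decreases by at least $\ell^{-C}$. Hence
$$\mathcal N_x\leq1+\ell^C\delta+CWN/t .$$
By \eqref{down}, the average of $\delta$ over the stacks is at most $\ell^C/W$. If $0<\varrho(w)<1$, then $w+[0,r[^d$ contains a bad site, so the average of $N$ is at most $\ell^CR^dW^D$. Since $t=R^dW^{D+2}$, the average of $\mathcal N_x-1$ over $x$ is at most $\ell^C/W$. The events we discarded have probability at most $e^{-c\ell}$, and $\mathcal N_x\leq CL$ always. Finally, $E_Q(\mathcal N_x)$ does not depend on $x$, by translation invariance. \qed

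\section{The height of the interface}\label{s.height}
Let $h_x$ be the lowest altitude of a site of the column $x$ outside $E_B$. Under $Q$, the field $(h_x)_{x\in\T}$ has stationary increments. For any such field and any $v\in\T$, we define $\gamma(v)$ as the smallest $s\geq t^2$ such that, for some real number $m(v)$,
$$P\big(|h_v-h_0-m(v)|\leq s\big)\geq0.99 .$$
We have $\gamma(-v)=\gamma(v)$, and $-m(v)$ is a possible choice for $m(-v)$.

\begin{defi}
A random vector $X\in\R^V$, with $V$ finite, is attractive if for each $\eta>0$ the function $y\mapsto E\big[(\eta-\osc(X-y))_+\big]$ is log-supermodular on $\R^V$.
\end{defi}

\begin{prop}\label{hyp}
The field $h$ has the following properties.
\begin{itemize}
\item[(H1)] If $|v|_\infty\leq1$, then $\gamma(v)=t^2$.
\item[(H2)] Uniformly in $v$ and $r\geq0$, $\ P\big(|h_v-h_0-m(v)|>r\gamma(v)\big)\leq Ce^{-cr}+o(1)$.
\item[(H3)] Let $V$ be a fixed finite set, and let $x_i\in\T$, $c_i\in\R$ and $s\geq t^2$ depend on $W$. Any subsequential limit in law of $\big((h_{x_i}-h_0-c_i)/s\big)_{i\in V}$ is attractive.
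\end{itemize}
\end{prop}
\begin{proof}
By (G3), the site defining $h_x$ is bad. So (H1) follows from proposition~\ref{thin}.

A \emph{window} is an interval $I=[\alpha,\alpha']$, with $\alpha'\leq\infty$, attached to a column. Consider windows $I_0,\dots,I_N$ attached to columns $x_0,\dots,x_N$. For each of them, we add to $T_a$ the sites of the column with $\alt>\alpha'$, and to $B_a$ those with $\alt\leq\alpha$. We say that the interface \emph{passes} if the enlarged sets are disconnected. By lemma~\ref{bhk}, the $Q_a$-probability of this event is a log-supermodular function of $a$ and of the endpoints of the windows. Hence the quantity
$$\mathcal G=\int_\R Q_a(\text{the interface passes})\,da$$
is a log-supermodular function of the endpoints. By vertical translation, $\mathcal G=E_Q(n_*)$, where $n_*$ is the number of the integers $j$ such that the interface passes through the windows $I_i+j$. We compare $n_*$ with
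$$g=\text{the length of the interval }\{\lambda\in\R:h_{x_i}\in I_i+\lambda\text{ for all }i\}.$$

In a thin column $x$, the sites below $h_x$ belong to $E_B$, and those above $h_x+t$ do not. By (G1) and (G2), the set $O(T_a)$ meets this column below $h_x+2t$, and $O(B_a)$ meets it above $h_x-2t$. So $|n_*-g|\leq5t$ when all the columns $x_i$ are thin.

Suppose that $I_0$ has a finite length $|I_0|\gg t$. If the interface passes, then (G1) and (G2), applied to the enlarged sets, give a bad site in the column $x_0$ whose altitude is within distance $1$ of both $I_0$ and $[a,a+M]$. Thus we always have $n_*\leq3|I_0|\mathcal N_{x_0}$. For $N$ fixed, proposition~\ref{thin} yields
\begin{equation}\label{G}
\mathcal G=E_Q(g)+o(|I_0|).
\end{equation}
We obtain (H3) by taking $I_i=c_i+s[y_i,y_i+\eta]$, dividing by $s$ and passing to the limit.

For (H2), let $s=\lceil2\gamma(v)\rceil$. For $k\in\Z$, let $s\Psi(k)$ be the value of $\mathcal G$ for the window $[0,s]$ in a column $x-v$ and the window $[k,\infty]$ in the column $x$. The function $\Psi$ is non-increasing. Since $\mathcal G$ is log-supermodular and invariant under integer shifts, we have $\Psi(k+j)\Psi(k-j)\leq\Psi(k)^2$. Here $g=s$ if $h_x-h_{x-v}\geq k$, and $g=0$ if $h_x-h_{x-v}\leq k-s$. With $k_0=\lfloor m(v)\rfloor$, the estimate \eqref{G} gives $\Psi\leq2$, $\Psi(k_0-s)\geq0.9$ and $\Psi(k_0+2s)\leq0.1$. Therefore
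\begin{equation}\label{Psi}
\Psi(k)\leq C\exp\Big(-c\,\frac{k-m(v)}{\gamma(v)}\Big).
\end{equation}
The probability that both columns are thin and $h_x-h_{x-v}\geq k$ is at most $2\Psi(k)$. This bounds the upper tail in (H2). For the lower tail, we exchange the two columns.
\end{proof}

\section{The packing estimate}\label{s.pack}
This section is independent of percolation. Let $V$ be a finite set with a root $o$, and let $\mathsf H=\{y\in\R^V:y_o=0\}$. Let $U:\R^V\to\R$ be smooth, submodular and invariant under the addition of constants. We assume that $\mu=e^{-U}dy$ is a probability measure on $\mathsf H$. The Hessian of $U$ at any point has the form
\begin{equation}\label{hess}
(f,g)\mapsto\sum_{x,x'}c_{xx'}(f_x-f_{x'})(g_x-g_{x'}),\qquad c_{xx'}\geq0,
\end{equation}
so $U$ is convex. We write $|\cdot|$ for the Euclidean norm and $\|\cdot\|$ for the Hilbert--Schmidt norm.

\begin{thm}\label{pack}
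Let $0<s\leq\epsilon\leq1$, and let $V$ be partitioned into $N$ blocks. Let $A_1,\dots,A_J$ be compact subsets of $\mathsf H$ with $\mu(A_i)\geq\alpha>0$. Suppose that each $y\in\bigcup A_i$ satisfies $|y|_\infty\leq1/\alpha$ and has oscillation at most $\epsilon$ on each block. Then there exist $y^i\in A_i$ with the following property. Let $\bar y$ be their mean and let
$$\zeta(x)=(y^i_x-\bar y_x)_{1\leq i\leq J}\in\R^J .$$
Any subset of $\zeta(V)$ whose points are at mutual supremum distance at least $s$ has cardinality at most
$$C\lambda^3\Big(N+\frac{\epsilon^2}{s^2}\Big),\qquad\text{where }\lambda=\ln\frac{3|V|}s .$$
\end{thm}

\noindent Here and in the whole section, the constants depend only on $J$ and $\alpha$. The idea is to raise or lower $\bar y$ on the sets where $\zeta$ is nearly constant. This costs little energy. If there were too many such sets, we could use these moves to build an injective map whose image has measure larger than $1$.

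\subsection{The barycentre}
Let $\mu_i=\mu(\,\cdot\mid A_i)$. We use the Wasserstein barycentre of Agueh and Carlier \cite[proposition~3.8 and theorem~5.1]{AC}. It is a probability measure $\nu$ on $\mathsf H$, with a bounded density $\rho$, for which there exist convex functions $\Phi_i$ such that $\nabla\Phi_i$ pushes $\nu$ to $\mu_i$ and
$$\sum_i\Phi_i(z)\leq\frac J2|z|^2\quad\text{for all $z$, with equality $\nu$-almost everywhere}.$$
At a point $z$ of equality, each $\Phi_i$ is differentiable, we have $\sum\nabla\Phi_i(z)=Jz$, and
$$0\leq\Phi_i(z+w)-\Phi_i(z)-\nabla\Phi_i(z)\cdot w\leq\frac J2|w|^2\qquad\text{for all }w.$$
For two such points $z,z'$, these inequalities give
$$(\nabla\Phi_i(z)-\nabla\Phi_i(z'))\cdot w\leq\frac J2\big(|w|^2+|z-z'|^2\big)\qquad\text{for all }w.$$
Hence there is a Borel set $\mathcal C$ of full $\nu$-measure on which $\rho>0$ and each $\nabla\Phi_i$ is $J$-Lipschitz with values in $A_i$. The derivatives of a Lipschitz map on $\mathcal C$ are defined almost everywhere, through any Lipschitz extension. For $z\in\mathcal C$, we take $y^i=\nabla\Phi_i(z)$. Then $\bar y=z$ and $\zeta_i=y^i-z$.

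We define the convex function
$$\mathcal R_z(w)=U(z+w)-U(z)-\nabla U(z)\cdot w\geq0,$$
and we set $\mathcal E(z)=\sum_i\mathcal R_z(\zeta_i)$. Since $\sum\zeta_i=0$, we have $\mathcal E(z)=\sum_i(U(y^i)-U(z))$. McCann's Jacobian equation \cite{McC} states that, $\nu$-almost everywhere,
$$\ln\rho(z)=-U(y^i)-\ln\mu(A_i)+\ln\det(I+\nabla\zeta_i).$$
The matrix $I+\nabla\zeta_i$ is symmetric with eigenvalues in $]0,J]$, so that
$$\ln\det(I+\nabla\zeta_i)\leq\tr\nabla\zeta_i-c\|\nabla\zeta_i\|^2 .$$
We sum over $i$, which cancels the traces, and we integrate. With $\Ent=E_\nu(\ln\rho+U)\geq0$, we get
\begin{equation}\label{budget}
\Ent+E_\nu(\mathcal E)+E_\nu\Big(\sum_i\|\nabla\zeta_i\|^2\Big)\leq C .
\end{equation}

\subsection{The energy of the bumps}
Let $\omega\in[0,s]^J$ and $\vartheta\in[0,s/8]$ be two parameters. For $k\in\Z^J$, let $\Delta_k$ be the open cube $\omega+s(k+\,]0,1[^J)$. We define the bump $b_k\in\R^V$ by
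$$b_k(x)=\big(\dist(\zeta(x),\R^J\setminus\Delta_k)-\vartheta\big)_+ .$$
The bumps depend on $z$, take values in $[0,s]$, and have disjoint supports. They vanish unless $k$ belongs to a fixed box, whose side is a power of $2$ not exceeding $C/s$. We consider only the indices in this box.

\begin{lem}\label{razb}
If $|c_k|\leq1/(4J)$ for all $k$, then $\mathcal R_z\big(\sum c_kb_k\big)\leq C\lambda\,\mathcal E(z)$.
\end{lem}
\begin{proof}
We drop $z$ from the notation. Let $\phi:\R\to\R$ be non-decreasing and $1$-Lipschitz, and let $w\in\R^V$. The form \eqref{hess} is non-negative on the pair $\phi(w),w-\phi(w)$. Integrating it, we obtain
$$\mathcal R(w)\geq\mathcal R(\phi(w))+\mathcal R(w-\phi(w))\geq\mathcal R(\phi(w)).$$
Any $1$-Lipschitz function can be written as $\phi_1(r)+\phi_2(-r)$ with $\phi_1,\phi_2$ as above. Moreover $\mathcal R(\pm\zeta_i/J)\leq\mathcal E$, by convexity and because $\sum\zeta_i=0$. So $\mathcal R(\phi(\zeta_i)/2J)\leq\mathcal E$ for any $1$-Lipschitz function $\phi$.

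We fix a sign. For a set of indices $\mathsf A$, we put $f(\mathsf A)=\mathcal R(\pm\frac1{2J}\sum_{k\in\mathsf A}b_k)$. This set function is non-negative and submodular. If $\mathsf A$ is a product set, then $\sum_{\mathsf A}b_k=\min_i\phi_i(\zeta_i)$ for some $1$-Lipschitz functions $\phi_i$. The submodularity of $\mathcal R$ then gives $f(\mathsf A)\leq J\mathcal E$.

To reach all the sets, we use Razborov's argument on submodular complexity measures \cite{Raz}. We code $k$ by the $n_1\leq C\lambda$ binary digits of its coordinates. Let $\mathsf A,\mathsf A'$ be independent and uniform among the sets determined by the first $j$ digits, and let $e_j=Ef(\mathsf A)$. Let $\mathsf X$ be the product set on which the next digit is $1$. The set
$$(\mathsf A\cap\mathsf X)\cup(\mathsf A'\cap\mathsf X^c)=(\mathsf A\cup\mathsf X^c)\cap(\mathsf A'\cup\mathsf X)$$
is uniform among those determined by $j+1$ digits. We use both expressions, and the fact that $\mathsf A'$ has the law of $\mathsf A$:
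$$2e_{j+1}\leq E\big[f(\mathsf A\cap\mathsf X)+f(\mathsf A\cup\mathsf X)+f(\mathsf A\cap\mathsf X^c)+f(\mathsf A\cup\mathsf X^c)\big]\leq2e_j+2J\mathcal E .$$
Thus $e_{n_1}\leq(n_1+1)J\mathcal E$. Any given set is the symmetric difference of two dependent uniform sets, whence $f\leq4e_{n_1}$. The lemma follows by convexity.
\end{proof}

\subsection{Proof of theorem~\ref{pack}}
We discard the index $k$ such that $0\in\Delta_k$, if there is one. All the remaining bumps belong to $\mathsf H$. Let $\Pi$ be the operator which averages over each block, and let $g=z-\Pi z$. We have $|g|_\infty\leq\epsilon$ on $\mathcal C$. We define
$$F_k=\frac{\sum_xb_k(x)^2g_x}{|b_k|^2},\qquad\sigma_k=\frac{\sum_xb_k(x)^3}{|b_k|^2},$$
with $F_k=\sigma_k=0$ if $b_k=0$. Let $0<\kappa\leq1/(2\epsilon)$, and let $\theta\leq1/(8J)$ be a small constant. For a family of signs $\xi=(\xi_k)$, we set
$$w_\xi(z)=\theta\sum_k\big(\xi_k+\kappa F_k(z)\big)\,b_k(z).$$

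\paragraph{Step 1: the map $z\mapsto z+w_\xi(z)$ is injective.} Under a variation $(\dot\zeta,\dot g)$, we have, when $b_k\neq0$,
\begin{equation}\label{Fdot}
\dot F_k=\frac{b_k^2\cdot\dot g}{|b_k|^2}+a_k\cdot\dot b_k,\qquad a_k=\frac{2b_k(g-F_k)}{|b_k|^2},\qquad|a_k|\leq\frac{4\epsilon}{|b_k|}.
\end{equation}
The derivative of a Lipschitz function vanishes almost everywhere on its zero set. So the variation of $(\xi_k+\kappa F_k)b_k$ is carried by the support of $b_k$, and its norm is at most $6|\dot b_k|+|\dot g\,1_{b_k>0}|$. The supports being disjoint, $w_\xi$ is a $C\theta$-Lipschitz function of $(\zeta,g)$ on the convex set $\{|g|_\infty\leq\epsilon\}$. We fix $\theta$ so small that $w_\xi$ is $\frac12$-Lipschitz on $\mathcal C$. The map is then injective, and the area formula gives
\begin{equation}\label{area}
\int_{\mathcal C}e^{-U(z+w_\xi(z))}\det(I+\nabla w_\xi(z))\,dz\leq1 .
\end{equation}

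\paragraph{Step 2: the map expands the measure.} We draw $z$ according to $\nu$. Given $z$, we draw independent signs $\xi_k$ with means $-\kappa F_k(z)$. Then $w_\xi(z)$ has conditional mean zero. Let $\mathsf n(z)$ be the number of the non-zero bumps. The relative entropy of these signs with respect to uniform signs is at most $\kappa^2\epsilon^2\mathsf n$. We average \eqref{area} over uniform signs and we apply Jensen's inequality:
$$E\big[\ln\det(I+\nabla w_\xi)\big]\leq\Ent+E\big[\mathcal R_z(w_\xi)\big]+\kappa^2\epsilon^2E(\mathsf n)\leq C\lambda+\kappa^2\epsilon^2E(\mathsf n).$$
The last inequality comes from lemma~\ref{razb} and \eqref{budget}.

Since the operator norm of $\nabla w_\xi$ is at most $1/2$, we have $\ln\det(I+\nabla w_\xi)\geq\tr\nabla w_\xi-\|\nabla w_\xi\|^2$. Moreover
$$\nabla w_\xi=\theta\sum_k(\xi_k+\kappa F_k)\nabla b_k+\theta\kappa\sum_kb_k\otimes\nabla F_k,\qquad\sum_k\|\nabla b_k\|^2\leq\sum_i\|\nabla\zeta_i\|^2 .$$
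The first sum in $\nabla w_\xi$ has conditional mean zero. By \eqref{Fdot},
$$b_k\cdot\nabla F_k\geq\sigma_k-\max\Pi b_k-4\epsilon\|\nabla b_k\|,\qquad\|\nabla w_\xi\|^2\leq C\sum_k\|\nabla b_k\|^2+C\kappa^2s^2\mathsf n .$$
Since $\sum_kb_k\leq s$, we have $\sum_k\max\Pi b_k\leq Ns$. For each non-zero bump, we use the bound $2\kappa\epsilon\|\nabla b_k\|\leq\kappa^2\epsilon^2+\|\nabla b_k\|^2$. With \eqref{budget} and $s\leq\epsilon$, we arrive at
\begin{equation}\label{key}
\kappa\,E\Big(\sum_k\sigma_k\Big)\leq\kappa Ns+C\lambda+C\kappa^2\epsilon^2E(\mathsf n).
\end{equation}

\paragraph{Step 3: the average over the parameters.} Let $\mathsf p(z)$ be the maximal number of points of $\zeta(V)$ at mutual distance at least $s$. Sorting the cubes by the parities of their indices, we see that $\mathsf n\leq2^J\mathsf p$.

We fix $z$ and $\mathsf p$ such points, and we take $\omega,\vartheta$ uniform. No two of these points lie in the same cube. Each of them is at depth at least $s/4$ in its cube with probability $2^{-J}$. Let $\Delta_k$ be a cube containing such a deep point. For all $\vartheta$, we have $(s/8)^2\leq|b_k|^2\leq|V|s^2$. By the Cauchy--Schwarz inequality,
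$$\frac1{\sigma_k}\leq\frac{\sum_xb_k(x)}{|b_k|^2}=-\frac12\frac{d}{d\vartheta}\ln|b_k|^2 .$$
So the average of $1/\sigma_k$ over $\vartheta$ is at most $C\lambda/s$, and that of $\sigma_k$ is at least $cs/\lambda$. Taking the discarded cube into account, the average of $\sum\sigma_k$ is at least $(cs/\lambda)(2^{-J}\mathsf p-1)$. We average \eqref{key} and we obtain
$$\Big(\frac{c\kappa s}\lambda-C\kappa^2\epsilon^2\Big)E(\mathsf p)\leq C\kappa Ns+C\lambda .$$
We choose $\kappa=c's/(\lambda\epsilon^2)$ with $c'$ small. This gives $E(\mathsf p)\leq C\lambda N+C\lambda^3\epsilon^2/s^2$, and some $z\in\mathcal C$ satisfies $\mathsf p(z)\leq E(\mathsf p)$. \qed

\section{Two distant columns with close heights}\label{s.rigid}
\begin{prop}\label{rigid}
Let $D\geq2$. Consider a sequence of random fields on $\T$, with stationary increments, which satisfy (H1), (H2), (H3). For $W$ large, there exists $v\in\T$ such that $|v|_\infty\geq L/4$ and $\gamma(v)\leq t^4$.
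\end{prop}
\begin{proof}
Suppose that this fails along a subsequence. We keep only the first two coordinates of $\T$. For $t^2\leq\rho\leq t^4$, the set $\Omega(\rho)=\{v:\gamma(v)\leq\rho\}$ lies in $\{|v|_\infty<L/4\}$, and we view it as a subset of $\Z^2$. By (H2), there is a constant $K\geq2$ such that
\begin{equation}\label{quasi}
\gamma(v+v')\leq K\max(\gamma(v),\gamma(v')).
\end{equation}

\paragraph{Step 1: the choice of a scale.} Let $\delta=3\beta$. We choose $\rho\in[t^2,t^4]$ which minimises $|\Omega(\rho)|\rho^{-\delta}$ up to a factor $2$. Since $1\leq|\Omega(\cdot)|\leq t^{2\beta}$, we have $\rho\geq t^3$. Moreover $|\Omega(\theta\rho)|\geq\theta^\delta|\Omega(\rho)|/2$ for $1/t\leq\theta\leq1$. We set
$$\Omega=\Omega(\rho/K),\qquad\bar\gamma(v,v')=\gamma(v-v')/\rho .$$
Consider points of $\Omega$ whose mutual $\bar\gamma$-distances exceed a fixed $\theta\leq1$. By \eqref{quasi}, the translates of $\Omega(\theta\rho/K)$ by these points are disjoint subsets of $\Omega(\rho)$. So there are at most $C\theta^{-\delta}$ points.

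Let $k$ be a large integer, independent of $W$. No constant below depends on $k$. We choose $\{0\}=V_0\subset\dots\subset V_k=V$, where $V_j$ is a maximal subset of $\Omega$ whose mutual $\bar\gamma$-distances exceed $4^{-j}$. Then $|V_j|\leq C4^{j\delta}$. For $v\in\Omega$, we choose $\pi_j(v)\in V_j$ with $\bar\gamma(v,\pi_jv)\leq4^{-j}$.

\paragraph{Step 2: the limiting field.} We label the points of $V$ and we extract a subsequence along which the labelled sets $V_j$ are constant and $\bar\gamma$ converges on $V\times V$. By (H2), we may also assume that $((h_v-h_0-m(v))/\rho)_{v\in V}$ converges in law. Let $X$ be the limit minus its mean. It is attractive, by (H3).

Let $v\neq v'$ be in $V$. By (H2), the variable $(X_v-X_{v'})/\bar\gamma(v,v')$ has uniformly exponential tails. By the minimality of $\gamma$, its absolute value exceeds $1/2$ with probability at least $0.01$. As it is centred, it exceeds some constant $c>0$ with probability at least $c$.

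Next, we use the usual chaining argument. Outside an event of probability at most $\sum_jC4^{2j\delta}\exp(-cC'2^j)$, we have $|X_v-X_{v'}|\leq C'2^{-j}$ for all $j<k$ and all $v,v'\in V_{j+1}$ with $\bar\gamma(v,v')\leq K^24^{-j}$. This probability is small if $C'$ is large. Summing along the sequences $\pi_j(v)$ and $\pi_j(v')$, we get $|X_v-X_{v'}|\leq CC'\bar\gamma(v,v')^{1/2}$ for all $v,v'\in V$.

We now smooth $X$. We add to each coordinate an independent uniform variable on $[-\eta',0]$ and an independent centred Gaussian variable of variance $\eta'$, and we subtract the coordinate at $0$. The resulting law $\mu$ has a density $e^{-U}$ on $\{y_0=0\}$, where $e^{-U}$ is proportional to the Gaussian convolution of $y\mapsto E(\eta'-\osc(X-y))_+$. The Gaussian kernel is log-supermodular, so $U$ satisfies the assumptions of section~\ref{s.pack}. There are constants $c_1,C_1$ such that, for $\eta'$ small and all distinct $v,v'\in V$, the set
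$$A_{vv'}=\Big\{y:\ y_0=0,\quad y_v-y_{v'}\geq c_1\bar\gamma(v,v'),\quad|y_x-y_{x'}|\leq C_1\bar\gamma(x,x')^{1/2}\ \ \forall x,x'\in V\Big\}$$
has $\mu$-measure at least $c_1$.

\paragraph{Step 3: few separated points.} Let $j_0$ be a constant to be chosen. We apply theorem~\ref{pack} to the sets $A_{vv'}$ indexed by the ordered pairs of distinct points of $V_{j_0}$. The blocks are the fibres of $\pi_j$, with $j=\lfloor k/(2\delta)\rfloor$. Thus $N\leq C2^k$, and we can take $\epsilon=C2^{-j}$. We extend the map $\zeta$ to $\Omega$ by $\zeta(v)=\zeta(\pi_kv)$. Whatever the points chosen in the sets $A_{vv'}$, we have
\begin{equation}\label{up}
|\zeta(v)-\zeta(v')|_\infty\leq C_2\max\big(\bar\gamma(v,v')^{1/2},2^{-k}\big)\qquad\text{for }v,v'\in\Omega,
\end{equation}
where $C_2$ does not depend on $j_0$. We take $s=C_22^{-k}$. The theorem provides $\zeta$ such that any set of points of $\zeta(\Omega)$ at mutual distance at least $s$ has cardinality at most
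\begin{equation}\label{few}
C(j_0)\,k^3\big(2^k+4^{k-j}\big).
\end{equation}

\paragraph{Step 4: many separated points.} For distinct $v,v'\in V_{j_0}$, we compare the coordinates of $\zeta$ indexed by $(v,v')$ and $(v',v)$. This gives $|\zeta(v)-\zeta(v')|_\infty\geq c_1\bar\gamma(v,v')$. We set $c_2=c_1/(2K^2)$ and $r_0=c_2/K^2$, and we fix $0<\eta\leq K^{-2}$ such that $C_2\eta^{1/2}\leq r_0/2$. By \eqref{quasi} and \eqref{up}, we can choose $j_0$ so that, for $v,v'\in\Omega$,
\begin{equation}\label{low}
\bar\gamma(v,v')\geq\eta\quad\Longrightarrow\quad|\zeta(v)-\zeta(v')|_\infty\geq c_2\bar\gamma(v,v').
\end{equation}

Two points of $\Z^2$ are $*$-neighbours if they are at supremum distance $1$. By (H1) and \eqref{up}, the map $\zeta$ changes by at most $s$ between $*$-neighbours. For $r\in[r_0/2,r_0[$, let $\mathcal C_r$ be the $*$-connected component of $0$ in $\{v\in\Omega:|\zeta(v)|_\infty\leq r\}$. By \eqref{low}, its points satisfy $\bar\gamma(v,0)<K^{-2}$, so their neighbours belong to $\Omega$. Let $\Gamma_r$ be the set of the sites adjacent to $\mathcal C_r$ in the unbounded component of its complement. This set is $*$-connected \cite[lemma~2.1]{DP}, and its diameter exceeds that of $\mathcal C_r$. Moreover $r<|\zeta|_\infty\leq r+s$ on $\Gamma_r$.

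Fix $v_0\in\Gamma_r$. Suppose that $\bar\gamma(v,v_0)\leq\eta$ for all $v\in\Gamma_r$. Then $\Gamma_r-v_0$ is a $*$-connected subset of $\Omega$ containing $0$, on which $|\zeta|_\infty\leq r$ by \eqref{up}. It is thus contained in $\mathcal C_r$, which is impossible in view of the diameters. So, by \eqref{low}, there is a $*$-path in $\Gamma_r$ along which $|\zeta-\zeta(v_0)|_\infty$ goes from $0$ to at least $c_2\eta$, by steps of size at most $s$. Hence $\zeta(\Gamma_r)$ contains $c/s$ points at mutual distance at least $s$.

We let $r$ run over the multiples of $2s$ in $[r_0/2,r_0[$. We obtain $c/s^2\geq c'4^k$ points of $\zeta(\Omega)$ at mutual distance at least $s$. For $k$ large, this contradicts \eqref{few}.
\end{proof}

\section{The proof of the theorems}\label{s.end}
We come back to percolation. We first show that it is cheap to pin the interface near the floor of the slab in one column.

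\begin{lem}\label{pin}
For any $a$ and any column, the $Q_a$-probability that $O(B_a)$ avoids the sites of this column with $\alt>a+t$ is at least $\exp(-\ell^C)$.
\end{lem}
\begin{proof}
By \eqref{choiceM}, the set $O(T_a)$ meets $B_{a+1}$ with $Q_a$-probability at least $1/(3L)$. Let $t\leq r\leq L$. We apply proposition~\ref{dens}~(c) at a site of this intersection, with the radius $r/(10d)$. With probability at least $1/(4L)$, there is a vertical segment of at least $\ell^{-C}r$ sites, with altitudes in $[a-r,a+r]$, which avoids $O(B_a)$. So some deterministic segment $I$ of this kind satisfies $\varphi(I)\geq L^{-C}$. By (M3), so do all its translates lying above the altitude $a+r$. In the given column, $\ell^C$ of these translates cover the altitudes $]a+r,a+2r]$. We let $r$ run over $t,2t,4t,\dots$ and we apply (M1).
\end{proof}

\begin{proof}[Proof of theorem~\ref{main}]
We may assume that $\varepsilon<1$. We take $\beta=\lceil20/\varepsilon\rceil$ and the smallest $W$ such that $L\geq n^2$. Then $t^5\leq2n^{\varepsilon/2}$ for $n$ large. Let $u$ be any admissible slope. Propositions~\ref{hyp} and~\ref{rigid} apply to every sequence of slopes. So for $n$ large, uniformly in $u$, there is $v$ with $|v|_\infty\geq L/4$ and $\gamma(v)\leq t^4$. Replacing $v$ by $-v$ if necessary, we may assume that $m(v)\leq0$.

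We introduce the standard pair
$$B^\circ=\{\alt\leq0\},\qquad T^\circ=\{\alt>M\}\cup\big\{(x,z):\alt(x,z)>0,\ |x|_\infty>3n\big\},$$
and we write $P^\circ=P_{T^\circ,B^\circ}$. For $|x|_\infty\leq3n$, let $I_x$ be the set of the sites of the column $x$ with $\alt\leq t^5$. Consider the windows defining $\Psi(t^5)$, namely $[0,s]$ in the column $x-v$ and $[t^5,\infty]$ in the column $x$. For $a\in[0,1]$, let $T'$ be the union of $T_a$ and of the sites of the column $x-v$ with $\alt>s$. We have $T'\subset T^\circ$ and $B_a\supset B^\circ$. By lemma~\ref{pin} and (M2),
\begin{align*}
Q_a(\text{the interface passes})&=\frac{Z(T',B_a)}{Z_M}\,P_{T',B_a}\big(O(T')\cap I_x=\emptyset\big)\\
&\geq e^{-\ell^C}P^\circ\big(O(T^\circ)\cap I_x=\emptyset\big).
\end{align*}
We integrate over $a\in[0,1]$ and we use \eqref{Psi}:
\begin{equation}\label{column}
P^\circ\big(O(T^\circ)\cap I_x=\emptyset\big)\leq e^{\ell^C}s\Psi(t^5)\leq e^{-ct}.
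\end{equation}

Let $y=(x,z)$ satisfy $|x|_\infty\leq n$ and $2t^5\leq\alt(y)<2t^5+1$. Let $I$ be a vertical segment of at least $\ell^{-C}t^5$ sites in $\Lambda(y,t^5/d)$. In its column, the altitudes $]0,t^5]$ are covered by $\ell^C$ downward translates of $I$. By (M1), (M3) and \eqref{column}, the $P^\circ$-probability that $I$ avoids $O(T^\circ)$ is at most $\exp(-ct/\ell^C)$. Proposition~\ref{dens}~(c) and a union bound over $I$ give
\begin{equation}\label{point}
P^\circ\big(y\in O(B^\circ)\big)\leq e^{-c\ell}.
\end{equation}
By (M3), this holds whenever $|x|_\infty\leq n$ and $\alt(y)\geq2t^5$.

Now let $\Lambda,T,B$ be as in the theorem, with $B\neq\emptyset$, and let $y\in\Lambda$ be at distance at least $n^\varepsilon$ from $\conv B$. There is a unit vector $\mathbf n$ such that $\mathbf n\cdot(y-y')\geq n^\varepsilon$ for all $y'\in B$. By the symmetries of the lattice, we may assume that $\mathbf n_d=|\mathbf n|_\infty$. We choose the slope so that $|u_j+\mathbf n_j/\mathbf n_d|\leq W/L$ for $j<d$. We place $\Lambda$ in $\G$, translated vertically so that the maximal altitude of $B$ lies in $]-1,0]$. Then $B\subset B^\circ$, $\Lambda\cap T^\circ=\emptyset$ and $\alt(y)\geq n^\varepsilon-2\geq2t^5$.

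Let $T''=T\cup(\G\setminus\Lambda)$. The event $\{T''\nc B\}$ means that $T\nc B$ in $\Lambda$ and that the edges from $B$ to $\G\setminus\Lambda$ are closed. So $O(B)$ has the same law under $P_{T'',B}$ as in the theorem. Since $T''\supset T^\circ$, the property (M2) and \eqref{point} show that $y\in O(B)$ with probability at most $e^{-c\ell}$. We conclude by summing over $y$.
\end{proof}

\begin{proof}[Proof of corollary~\ref{dob}]
A pivotal edge has one endpoint in $O(T)$ and one in $O(B)$. Theorem~\ref{main}, applied to $B$ and to $T$, gives the result for $\mathcal P$. Given the other edges of $Y$, an edge is closed if it is pivotal, and otherwise it is open with probability $p$. Since $X\geq Y$,
$$P(e\in\mathcal I)=p-P(e\text{ is open in }Y)=p\,P(e\in\mathcal P).$$
We sum over the edges at distance at least $n^\varepsilon$ from $H$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{height}]
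We keep the same scales, with $d=D+1$, and we let the constants depend on $u$ and $\mathcal V$. We may assume that $\mathcal V\geq0$. Let $u'\in L^{-1}\Z^D$ be within distance $1/L$ of $u$. We consider the model on the functions satisfying $\phi_{x+Le_i}=\phi_x+Lu'_i$, modulo constants. The field $h_x=\phi_x-u'\cdot x$ on $\T$ has stationary increments.

Let $\mathcal H$ be the energy per period. The configuration $\lfloor u'\cdot x\rfloor$ shows that $\sum e^{-\mathcal H}\geq e^{-CL^D}$. Keeping only the edges of a spanning tree, we get $\sum e^{-\mathcal H/2}\leq e^{CL^D}$. By Jensen's inequality, $E(\mathcal H)\leq CL^D$. As $\mathcal V$ grows at least linearly, stationarity gives $E|h_{e_i}-h_0|\leq C$, which implies (H1).

Since $\mathcal V$ is convex, the weight $e^{-\mathcal H}$ is log-supermodular. Given windows $I_i$, let $\mathcal G$ be the expected number of the integers $j$ such that $h_{x_i}\in I_i+j$ for all $i$. It is a log-supermodular function of the endpoints, and $|\mathcal G-E(g)|\leq1$. The proof of proposition~\ref{hyp} therefore applies, with every column counted as thin. It gives (H3), and (H2) without the term $o(1)$. By proposition~\ref{rigid}, there is $v$ with $|v|_\infty\geq L/4$ and $P(h_v-h_0\geq t^5)\leq Ce^{-ct}$.

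Let $x\in[-n,n]^D$, so that $x-v$ is outside this box. We fix the additive constant by requiring that $h_{x-v}\in[1,2[$. By stationarity, the event that $h\geq h_{x-v}$ everywhere outside the box has probability at least $L^{-D}$. On this event, the values of $\phi$ around the box are at least $\lfloor u\cdot x'\rfloor$ at each site $x'$. The law inside the box is increasing in the boundary values. So, for the measure of the theorem,
$$P\big(\phi_x-u\cdot x\geq t^5+3\big)\leq CL^De^{-ct}.$$
We apply the same argument to $-\phi$ and we sum over $x$.
\end{proof}

\end{document}
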